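\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,xspace}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\mm}{\textsc{Matroid Median}\xspace}
\newcommand{\km}{\textsc{$k$-Median}\xspace}
\newcommand{\rbm}{\textsc{Budgeted Red-Blue Median}\xspace}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\bid}{\mathrm{bid}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\LP}{\mathit{LP}}

\title{A 2.42-Approximation for Matroid Median\\ by an Ascending Auction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \mm we must serve clients in a metric space from a set of facilities that is independent in a given matroid. The problem contains \km, \rbm, and the version with any number of facility colours.

We give a deterministic, combinatorial $(29/12+\epsilon)$-approximation for every matroid, running in time polynomial in the input size and $1/\epsilon$. The previous guarantee was $7.081$, due to Krishnaswamy, Li, and Sandeep [2018]. Ours also improves the $5+\epsilon$ of Friggstad and Zhang [2016] for two colours. It allows opening costs and penalties and holds against the natural LP relaxation, so the integrality gap of that relaxation lies between $2$ and $29/12<2.42$.

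The algorithm is an ascending auction in which the matroid sets prices and clients bid for facilities. We also show that the constant $29/12$ in our bound for this auction cannot be lowered below $97/41>2.36$.
\end{abstract}

\section{Introduction}

Many location problems restrict which facilities may be open together. There may be a quota for each type of server, a storage limit at each site, or a fleet in which each vehicle can occupy only one position. Each of these restrictions is a matroid constraint.

An instance of \mm consists of facilities $F$ and clients $C$ with metric distances $d$, and a matroid on $F$ of rank $r$ given by an independence oracle. We assume loops have been deleted. Facility $i$ has an opening cost $f_i\ge 0$. Client $j$ has a demand $w_j>0$ and a penalty $\pi_j\in[0,\infty]$ per unit of unserved demand. We seek an independent set $S$ minimizing
\[
\cost(S):=\sum_{i\in S}f_i+\sum_{j\in C}w_j\min\{d(j,S),\pi_j\},
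\]
where $d(j,S)=\min_{i\in S}d(i,j)$ and $d(j,\emptyset)=\infty$. We assume some solution has finite cost. The usual form of the problem has $f_i=0$ and $\pi_j=\infty$. In that form, uniform matroids give \km and partition matroids with two parts give \rbm.

The natural relaxation, whose optimum value we call $\LP$, minimizes
\[
\sum_i f_iy_i+\sum_{i,j}w_jd(i,j)x_{ij}+\sum_jw_j\pi_jz_j
\]
over $x,y,z\ge0$ subject to
\begin{equation}\label{eq:lp}
\sum_i x_{ij}+z_j=1\ \ \forall j,\qquad x_{ij}\le y_i\ \ \forall i,j,\qquad \sum_{i\in A}y_i\le\rk(A)\ \ \forall A\subseteq F.
\end{equation}
We fix $z_j=0$ when $\pi_j=\infty$.

\subsection{Previous Work}

Hajiaghayi, Khandekar, and Kortsarz \cite{HKK12} gave the first constant-factor approximation for \rbm, using local search. Friggstad and Zhang \cite{FZ16} proved that multiple swaps achieve $5+\epsilon$ and no better, and asked what can be done with more colours. Swaps of bounded size fail when the number of colours is unbounded \cite{KKNSS11}.

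For general matroids, the polynomial-time algorithms have been based on LP rounding. Krishnaswamy et al.\ \cite{KKNSS11} obtained ratio $16$, Charikar and Li \cite{CL12} obtained $9$, and Swamy \cite{S16} obtained $8$, or $24$ with penalties. The best ratio we know of is $7.081$, by Krishnaswamy, Li, and Sandeep \cite{KLS18}. Ratio $2+\epsilon$ is possible in time exponential in the rank \cite{CGKLL19}. Two other special cases have better bounds than the general one: $1+2e\approx6.44$ for \textsc{Data Placement} \cite{E26} and $3+\epsilon$ for \textsc{Mobile Facility Location} \cite{AFS13}.

Progress on \km has been much faster. Its ratio fell to $2+\epsilon$ \cite{CGLSS25,BGHLWW26} and then below $2$ \cite{B26}, and a recent preprint \cite{O26} reaches $1+2/e+\epsilon$. These results concern a single cardinality constraint. The lower bounds for \km do carry over to \mm: it is hard to approximate better than $1+2/e$, and the integrality gap of \eqref{eq:lp} is at least $2$ \cite{JMS02}.

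\subsection{Our Results and Techniques}

Our algorithm is an auction with a price increment $\delta>0$. It is stated as Algorithm~\ref{alg:auction}, and its guarantee is as follows.

\begin{theorem}\label{thm:main}
Suppose all penalties are finite. The auction returns an independent set $S$ such that, for every $x,y,z\ge 0$ satisfying \eqref{eq:lp},
\[
\cost(S)\le\sum_i f_iy_i+\frac{29}{12}\sum_{i,j}w_jd(i,j)x_{ij}+\sum_jw_j\pi_jz_j+r\delta .
\]
\end{theorem}

Truncating the penalties and choosing $\delta$ appropriately gives our main result.

\begin{theorem}\label{thm:poly}
For every $\epsilon\in(0,1]$, a deterministic algorithm finds a solution to \mm of cost at most $(29/12+\epsilon)\cdot\LP$ in time polynomial in the input size and $1/\epsilon$. In particular, \mm has a polynomial-time $2.42$-approximation, and the integrality gap of \eqref{eq:lp} is at most $29/12$.
\end{theorem}

The ratio $2.42$ therefore holds for \rbm and for any number of colours. It also holds for the two other special cases above, by the reductions in \cite{S16}. For \textsc{Data Placement}, a facility is a pair (site, object), different objects lie in far-apart copies of the metric, and the matroid enforces the site capacities. For \textsc{Mobile Facility Location}, a facility is a pair (vehicle, destination), its opening cost is the cost of the move, and the matroid allows one move per vehicle.

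There is little room to sharpen Theorem~\ref{thm:main} without changing the algorithm.

\begin{theorem}\label{thm:gap}
Theorem~\ref{thm:main} becomes false if $29/12$ is replaced by any constant less than $97/41$, even for a partition matroid and points on a line.
\end{theorem}

The auction keeps an independent set of open facilities, each tagged with the price at which it was bought. Clients can buy another facility by outbidding the cheapest one that it could replace. Prices only rise. At the end they act as Lagrange multipliers for all the rank constraints, and the open set satisfies complementary slackness. No rounding step is needed.

The difficulty is that the matroid may close any facility at any time. Dual fitting for greedy facility location relies on connected clients staying connected, which fails here. We address this by letting a client bid its current cost minus \emph{twice} its distance to the facility. Now fix any facility $o$. A client that pays for a purchase can be charged more than twice its distance to $o$ only if that purchase brings the open set closer to $o$. These improvements cover disjoint ranges of distances, whatever is closed in between. We bound the overcharge by averaging the bids for $o$ over the moments of these improvements and the end of the auction.

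Several ingredients come from earlier work. Bidding for facilities and analyzing one facility at a time are due to Jain et al.\ \cite{JMMSV03}. Bids that scale the distance by a factor above one were used by Charikar et al.\ \cite{CCGGLW25} and Buhai et al.\ \cite{B26}, in algorithms that never close a facility. Following a primal-dual solution as prices change was used for one cardinality constraint in \cite{ARS03,ANSW20}. Ascending auctions are classical \cite{KC82,B88} and have been applied to matroid intersection (see \cite{HK26}). Evicting the cheapest element of a circuit is familiar from streaming algorithms \cite{CK15}. Our contribution is to combine these, and to prove a Lagrangian guarantee that survives arbitrary closures and price increases.

\subsection{Organization}

Section~\ref{sec:prelim} describes the auction and its basic properties. Theorems~\ref{thm:main} and~\ref{thm:poly} are proved in Section~\ref{sec:analysis}, and Theorem~\ref{thm:gap} in Section~\ref{sec:gap}. Section~\ref{sec:conclusion} states what remains open.

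\section{Notation and Preliminaries}\label{sec:prelim}

Write $[u]^+=\max\{u,0\}$, and write $S+i$ and $S-i$ for adding and removing one element. Penalties are finite everywhere except in the proof of Theorem~\ref{thm:poly}.

The state of the auction is an independent set $S$ with a \emph{tag} $t_s>0$ for each $s\in S$. If $S+i$ is dependent, let $K_i$ be its unique circuit. For $i\in F$ define
\[
q_i=\begin{cases}
t_i&\text{if } i\in S,\\
0&\text{if $i\notin S$ and $S+i$ is independent},\\
\min\{t_s: s\in K_i-i\}&\text{otherwise.}
\end{cases}
\]
The \emph{price} of $i$ is $p_i=f_i+q_i+\delta$. The total \emph{bid} for $i$ at a threshold $\tau\ge0$ is
\[
\bid_i(\tau)=\sum_{j\in C}w_j\big[\min\{d(j,S),\pi_j,\tau\}-2d(i,j)\big]^+ .
\]

\begin{algorithm}
\caption{The Ascending Auction for \mm}\label{alg:auction}
\begin{algorithmic}
\State $S\gets\emptyset$
\While{$\bid_i(\tau)\ge p_i$ for some $i\in F$ and $\tau\ge0$}
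\State Choose such a pair $(i,\tau)$ with $\tau$ as small as possible.
\State $t_i\gets q_i+\delta$
\If{$S+i$ is dependent}
\State Remove from $S$ an element of $K_i-i$ with the smallest tag.
\EndIf
\State $S\gets S+i$ \Comment{$i$ is \emph{bought}}
\EndWhile
\State \Return $S$
\end{algorithmic}
\end{algorithm}

Each $\bid_i$ is continuous, nondecreasing and piecewise linear, and $\bid_i(0)=0<p_i$. So the smallest $\tau$ exists and can be found in polynomial time. Just before $i$ is bought,
\begin{equation}\label{eq:purchase}
\bid_i(\tau)=p_i\qquad\text{and}\qquad \bid_o(\tau)\le p_o\ \text{ for all } o\in F.
\end{equation}
An open facility receives no bids, so the chosen $i$ is not already in $S$. A facility may be bought and closed many times.

\subsection{The Prices}

\begin{lemma}\label{lem:prices}
The auction has the following properties.
\begin{enumerate}
\item No price $p_i$ ever decreases.
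\item In every state, $\sum_i y_iq_i\le\sum_{s\in S}t_s$ for every $y\ge0$ satisfying the rank constraints in \eqref{eq:lp}.
\item There are at most $r\sum_jw_j\pi_j/\delta$ iterations.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u>0$ let $S^u=\{s\in S:t_s\ge u\}$. By definition, $q_i\ge u$ if and only if $i\in\spn(S^u)$.

For the first claim, it suffices to show that $\spn(S^u)$ never shrinks. The set $S^u$ loses an element only when buying some $i$ closes some $s$ with $t_s\ge u$. In that case every element of $K_i-s$, including $i$, has tag at least $u$ afterwards. So the new $S^u$ still spans $s$.

For the second claim,
\[
\sum_iy_iq_i=\int_0^\infty\sum_{i\in\spn(S^u)}y_i\,du\le\int_0^\infty|S^u|\,du=\sum_{s\in S}t_s .
\]

For the third claim, each iteration raises $\sum_{s\in S}t_s$ by exactly $\delta$. There are at most $r$ tags, and by \eqref{eq:purchase} each is at most $\sum_jw_j\pi_j$.
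\end{proof}

\subsection{The Charges}

From here on, $S$, $t$, $q$ and $p$ refer to the final state. Write $S=\{s_1,\dots,s_m\}$, ordered by the time each facility was last bought. We only need to look at $m+1$ \emph{moments} of the run.

For $k\le m$, moment $k$ is just before the last purchase of $s_k$. Let $S_k$ be the open set at that moment and $\tau_k$ the chosen threshold. Moment $m+1$ is the end of the run, with $S_{m+1}=S$ and $\tau_{m+1}=\max_j\pi_j$. A facility of $S$ stays open after its last purchase, so
\begin{equation}\label{eq:stay}
s_h\in S_k\qquad\text{whenever } h<k.
\end{equation}
This is the only relation between the sets $S_k$ that we use.

Let $\ell_{jk}=\min\{d(j,S_k),\pi_j,\tau_k\}$. The \emph{charge} of client $j$ is its final cost plus its payments for the facilities in $S$, per unit of demand:
\[
\alpha_j=\ell_{j,m+1}+\sum_{k=1}^m[\ell_{jk}-2d(j,s_k)]^+ .
\]
By \eqref{eq:purchase}, the demand-weighted payments for $s_k$ add up to $f_{s_k}+t_{s_k}$. Hence
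\begin{equation}\label{eq:charges}
\sum_jw_j\alpha_j=\cost(S)+\sum_{s\in S}t_s .
\end{equation}
Let $k(j)$ be the first $k\le m$ with $\ell_{jk}>2d(j,s_k)$, and let $k(j)=m+1$ if there is none.

\begin{lemma}\label{lem:charge}
Let $k=k(j)$. Then $\alpha_j\le\ell_{jk}\le\pi_j$. If $k\le m$, then moreover $\alpha_j\le\ell_{jk}-d(j,s_k)$.
\end{lemma}

\begin{proof}
If $k=m+1$ then $\alpha_j=\ell_{jk}$. Otherwise let $k=k_1<\dots<k_n\le m$ be the moments at which $j$ pays a positive amount, and put $k_{n+1}=m+1$. By \eqref{eq:stay}, $\ell_{j,k_{i+1}}\le d(j,s_{k_i})$ for $1\le i\le n$. Therefore
\[
\alpha_j=\ell_{jk}+\sum_{i=1}^n\big(\ell_{j,k_{i+1}}-2d(j,s_{k_i})\big)\le\ell_{jk}-\sum_{i=1}^nd(j,s_{k_i}).\qedhere
\]
\end{proof}

\section{Auction Analysis}\label{sec:analysis}

The analysis rests on one inequality for each facility.

\begin{theorem}\label{thm:local}
For every $o\in F$,
\[
\sum_{j\in C}w_j\Big[\alpha_j-\frac{29}{12}\,d(o,j)\Big]^+\le p_o .
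\]
\end{theorem}

Before proving it, we derive the two main theorems.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Using \eqref{eq:lp}, the bound $\alpha_j\le\pi_j$, and Theorem~\ref{thm:local},
\begin{align*}
\sum_jw_j\alpha_j&=\sum_{i,j}w_j\alpha_jx_{ij}+\sum_jw_j\alpha_jz_j\\
&\le\frac{29}{12}\sum_{i,j}w_jd(i,j)x_{ij}+\sum_iy_ip_i+\sum_jw_j\pi_jz_j .
\end{align*}
Lemma~\ref{lem:prices} and $\sum_iy_i\le r$ give $\sum_iy_ip_i\le\sum_if_iy_i+\sum_{s\in S}t_s+r\delta$. Substituting \eqref{eq:charges} on the left, the tags cancel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
For a guess $U>0$, run the auction with penalties $\min\{\pi_j,4U/w_j\}$ and increment $\delta=\epsilon U/(2|F|)$. By Lemma~\ref{lem:prices} there are at most $8|F|^2|C|/\epsilon$ iterations. Tags are multiples of $\delta$, so all numbers have polynomial size.

Suppose $\LP\le U$. By Theorem~\ref{thm:main}, the cost of the output under the truncated penalties is at most $\frac{29}{12}\LP+\epsilon U/2<4U$. So no client pays $4U/w_j$ per unit of demand, and this is also the cost under the original penalties. If $U\le2\LP$ as well, the cost is at most $(29/12+\epsilon)\LP$.

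The constraints \eqref{eq:lp} have coefficients in $\{0,\pm1\}$ and integer right-hand sides at most $|F|$. Hence there is an $N$, polynomial in the input size, such that $\LP$ and every finite solution cost are either $0$ or in $[2^{-N},2^N]$. We try every power of two in this range as $U$ and return the cheapest output. If $\LP>0$, some guess lies in $[\LP,2\LP]$. If $\LP=0$, the guess $2^{-N}$ gives cost below $2^{-N}$, and thus cost $0$. Letting $\epsilon\to0$ bounds the integrality gap.
\end{proof}

We now prove Theorem~\ref{thm:local}. Fix $o\in F$ and write $d_j=d(o,j)$. Let
\[
\beta_{jk}=[\ell_{jk}-2d_j]^+
\]
be the bid of $j$ for $o$ at moment $k$, per unit of demand. By \eqref{eq:purchase}, the stopping rule, and the fact that prices never decrease,
\begin{equation}\label{eq:nooverbid}
\sum_jw_j\beta_{jk}\le p_o\qquad\text{for } 1\le k\le m+1 .
\end{equation}
We will choose weights $\theta_1,\dots,\theta_{m+1}\ge0$ summing to $1$ such that every client $j$ satisfies
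\begin{equation}\label{eq:goal}
\alpha_j-2d_j-\sum_k\theta_k\beta_{jk}\le\frac5{12}\,d_j .
\end{equation}
This gives $[\alpha_j-\frac{29}{12}d_j]^+\le\sum_k\theta_k\beta_{jk}$. Multiplying by $w_j$, summing over $j$, and using \eqref{eq:nooverbid} then proves Theorem~\ref{thm:local}.

\subsection{Choosing the Weights}

Define
\[
L_k=\min\{d(o,S_k),\tau_k\},\qquad D_k=\max_{h>k}L_h,\qquad \rho_k=\frac{L_k-D_k}{D_k},
\]
where $D_{m+1}=0$, and $\rho_k=\infty$ whenever $D_k=0$. Thus $L_k$ is the truncated distance from $o$ to the open set, and $\rho_k$ measures how far it drops for good after moment $k$. The value $\rho_k$ can be negative.

By the triangle inequality, $\min\{d(j,S_k),\tau_k\}$ differs from $L_k$ by at most $d_j$. So
\begin{equation}\label{eq:lip}
\min\{L_k-d_j,\pi_j\}\le\ell_{jk}\le L_k+d_j .
\end{equation}
For $k\le m$, \eqref{eq:stay} gives $D_k\le d(o,s_k)$, and hence
\begin{equation}\label{eq:far}
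d(j,s_k)\ge[D_k-d_j]^+ .
\end{equation}

Let
\[
g(\rho)=\begin{cases}0&\text{if }\rho\le 3/25,\\ 2\rho/3&\text{if }\rho>3/25,\end{cases}
\]
with $g(\infty)=\infty$. The \emph{pivot} $k^*$ is the first $k$ with $\sum_{h\le k}g(\rho_h)\ge1$. It exists because $\rho_{m+1}=\infty$. Set
\[
\theta_k=g(\rho_k)\ \text{ for } k<k^*,\qquad \theta_{k^*}=1-\sum_{k<k^*}\theta_k,\qquad\theta_k=0\ \text{ for } k>k^* .
\]
The weights sum to $1$, and $0\le\theta_k\le g(\rho_k)$ for all $k$. We verify \eqref{eq:goal} in two cases.

\subsection{Case $k(j)<k^*$}

Here the bid of $j$ at moment $k=k(j)$ is enough. We have $k\le m$, $D_k>0$ and $\theta_k=g(\rho_k)<1$. Scale so that $D_k=1$, and write $\rho=\rho_k$, $\theta=\theta_k$ and $a=d_j$.

By \eqref{eq:lip}, the definition of $k(j)$, and \eqref{eq:far},
\[
1+\rho+a\ge\ell_{jk}>2d(j,s_k)\ge2(1-a),
\]
so $a>(1-\rho)/3$. By Lemma~\ref{lem:charge} and $\beta_{jk}\ge\ell_{jk}-2a$, the left side of \eqref{eq:goal} is at most $(1-\theta)(\ell_{jk}-2a)-d(j,s_k)$. It therefore suffices to show
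\begin{equation}\label{eq:early}
(1-\theta)(1+\rho-a)-[1-a]^+-\frac{5a}{12}\le0 .
\end{equation}

Note that $(1-\theta)\rho\le3/8$. This is clear if $\rho\le3/25$, and otherwise $(1-2\rho/3)\rho\le3/8$. Since $3/8<5/12$, inequality \eqref{eq:early} holds for all $a\ge1$.

On the range $(1-\rho)/3\le a\le1$, the left side of \eqref{eq:early} is affine in $a$. So only $a=(1-\rho)/3$ remains to be checked. There it equals
\[
\frac{41\rho-5-12\theta(2+4\rho)}{36}.
\]
If $\rho\le3/25$, the numerator is $41\rho-5<0$. Otherwise it is $-(32\rho^2-25\rho+5)$, which is negative because $25^2<4\cdot32\cdot5$. This proves \eqref{eq:goal} in this case.

\subsection{Case $k(j)\ge k^*$}

Now all of the weight lies at or before moment $k=k(j)$. At an earlier moment, $j$ may have bid little because it was near a facility that was later closed. We show that the total loss from this is small.

Write $a=d_j$ and $X=\alpha_j-2a$. We may assume $X>0$, as \eqref{eq:goal} is trivial otherwise. Lemma~\ref{lem:charge} and \eqref{eq:lip} give
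\[
X\le\beta_{jk},\qquad X\le\pi_j-2a,\qquad X\le L_k-a .
\]
In particular $a<L_k$.

Consider $h<k$. By \eqref{eq:lip}, either $\beta_{jh}\ge\pi_j-2a\ge X$ or $\beta_{jh}\ge L_h-3a$. Also $\beta_{jh}\ge0$. In either event,
\[
X-\beta_{jh}\le\min\big\{L_k-a,\ [L_k+2a-L_h]^+\big\}.
\]
The left side of \eqref{eq:goal} equals $\sum_{h\le k}\theta_h(X-\beta_{jh})$, and the term with $h=k$ is at most $0$. Since $\theta_h\le g(\rho_h)$, inequality \eqref{eq:goal} follows from the next lemma.

\begin{lemma}\label{lem:intervals}
For every moment $k$ and every $a$ with $0\le a<L_k$,
\[
\sum_{h<k}g(\rho_h)\cdot\min\big\{L_k-a,\ [L_k+2a-L_h]^+\big\}\le\frac{5a}{12}.
\]
\end{lemma}

\begin{proof}
Scale so that $L_k=1$, and let $\psi_a(u)=\min\{1-a,[1+2a-u]^+\}$. Let $H$ be the set of $h<k$ with $\rho_h>3/25$. By the definition of $D_h$, the intervals $(D_h,L_h]$ for $h\in H$ are pairwise disjoint, and each has $D_h\ge1$. We must show
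\begin{equation}\label{eq:sum}
\sum_{h\in H}\frac{L_h-D_h}{D_h}\,\psi_a(L_h)\le\frac{5a}8 .
\end{equation}
For $a\le1/3$ and $u\ge1$ we have
\[
\psi_a(u)\le[2a-(u-1)]^+\le3a\,[2/3-(u-1)]^+=3a\,\psi_{1/3}(u).
\]
So it is enough to treat $1/3\le a<1$.

Put $v=3a$ and $b=1-a$, so that $b\le1\le v$. The function $\psi_a$ equals $b$ up to $v$ and then falls with slope $-1$, reaching $0$ at $v+b$. Discard the intervals with $L_h\ge v+b$, which contribute nothing.

We claim that each remaining interval $(D,L]$ contributes at most
\begin{equation}\label{eq:split}
b\cdot(\text{its length below }v)+\frac{\psi_a(L)}{v}\cdot(\text{its length above }v).
\end{equation}
This is immediate if $L\le v$ or $D\ge v$. Otherwise write $D=v-u'$ and $L=v+u$ with $u,u'>0$. The contribution is
\[
\frac{(u'+u)(b-u)}{D}=\frac{u'b}{D}+u\cdot\frac{b-u-u'}{v-u'}\le u'b+u\cdot\frac{b-u}{v},
\]
where we used $D\ge1$ and $b-u\le v$. This proves the claim.

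The first terms of \eqref{eq:split} sum to at most $b(v-1)$. For the second terms, let $u_1,\dots,u_n$ be the lengths of the nonempty parts above $v$, from left to right. Let $u_{n+1}=b-u_1-\dots-u_n\ge0$. At the right end of the $i$th part, $\psi_a$ is at most $u_{i+1}+\dots+u_{n+1}$. So the second terms sum to at most
\[
\frac1v\sum_{i<i'}u_iu_{i'}=\frac1{2v}\Big(b^2-\sum_{i=1}^{n+1}u_i^2\Big).
\]
Let $c=3v/25$. For $2\le i\le n$, the $i$th part is a whole interval with $D_h\ge v$ and $\rho_h>3/25$, so $u_i^2\ge cu_i$. For $i\in\{1,n+1\}$ we use $u_i^2\ge cu_i-c^2/4$. Thus $\sum_iu_i^2\ge cb-c^2/2$, and the left side of \eqref{eq:sum} is at most
\[
Q:=(1-a)(3a-1)+\frac{(1-a)^2}{6a}-\frac{3(1-a)}{50}+\frac{27a}{2500}.
\]
Finally, put $s=a-1/2\ge-1/6$. The following decimals are exact:
\begin{align*}
6a\Big(\frac{5a}8-Q\Big)&=18a^3-21.6748a^2+8.36a-1\\
&=0.0113+0.1852s+5.3252s^2+18s^3\\
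&\ge0.0113+0.1852s+2.3252s^2 .
\end{align*}
The last quadratic has negative discriminant, so it is positive. Hence $Q\le5a/8$.
\end{proof}

This establishes \eqref{eq:goal} for every client and completes the proof of Theorem~\ref{thm:local}.

\section{A Bad Example for the Auction}\label{sec:gap}

We now prove Theorem~\ref{thm:gap}. Let $0<\delta<1$. All points lie on the real line and are named by their positions.
\begin{itemize}
\item The facilities are $0,7,19,110$, with opening costs $57-\delta,\,15,\,0,\,0$.
\item The clients are $0,11,19,100$, with demands $3,\,5,\,\delta,\,\delta$. Every penalty is $100$.
\item A set is independent unless it contains both $19$ and $110$. The rank is $3$.
\end{itemize}

The auction first buys facility $19$, at threshold $1$. In the next iteration, facility $7$ receives a bid of at most $3(19-14)=15$, which is below its price $15+\delta$. Facility $110$ receives no bid until the threshold exceeds $20$. So facility $0$ is bought, at threshold $19$. It lies in no circuit and is never closed.

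From then on, facility $7$ receives at most $5(11-8)=15$, so it is never bought. Facility $19$ receives at most $19\delta$, so its tag never exceeds $19\delta$. Whenever facility $110$ is closed, its price is therefore at most $20\delta$, while client $100$ bids at least $61\delta$ for it at threshold $100$. The auction must end with $S=\{0,110\}$, which costs $112+28\delta$.

The solution $\{7,110\}$ has opening cost $15$ and connection cost $41+22\delta$. If Theorem~\ref{thm:main} held with $\lambda$ in place of $29/12$, we would have
\[
112+28\delta\le15+\lambda(41+22\delta)+3\delta .
\]
Letting $\delta\to0$ gives $\lambda\ge97/41$. \qed

\section{Conclusion}\label{sec:conclusion}

An ascending auction approximates \mm within $2.42$ for every matroid, with opening costs and penalties, and without solving a linear program.

We have not determined the best possible ratio. The integrality gap of \eqref{eq:lp} lies in $[2,29/12]$, and we suspect that it equals $2$. Theorem~\ref{thm:gap} shows that a sharper version of Theorem~\ref{thm:main} for this auction will not prove that. Any ratio below $2$ needs a stronger lower bound than $\LP$. It remains open whether the threshold $1+2/e$ of \km can be reached in polynomial time for all matroids.

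\end{document}
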